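\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{main}[theorem]{Main Theorem}
\newtheorem{mainr}[theorem]{Main Realization Theorem}
\newtheorem{mainc}[theorem]{Classifying Space Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fK}{\mathfrak K}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Hom}{Hom}
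\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title{Realization of Moduli Spaces and Classifying Spaces\\ in Rational Homotopy Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Schlessinger and Stasheff presented the rational homotopy types with given cohomology $H$ as the quotient of a cone by a unipotent group and by $\Aut H$. We prove the converse: every such quotient of finite type occurs, together with its scheme structure and its stabilizers, for some finite dimensional $H$. More generally, the controlling dg Lie algebra and the group $\Aut H$ acting on it can be prescribed in any finite range of degrees. In particular, every linear algebraic group over $\Q$ gives the group of self-equivalences of a finite rational complex. By passing to a limit we remove the restriction on the range for classifying spaces: every simply connected rational space of finite type is $B\aut_1(X)$ for a simply connected rational space $X$ of finite type. This answers a question of Schlessinger.
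\end{abstract}

\tableofcontents

\section{Introduction}

We treat the classification of rational homotopy types as an inverse problem: the moduli space is given, and a cohomology algebra is sought. The direct problem was solved by Schlessinger and Stasheff \cite{SS}. They left open whether an arbitrary quotient variety can be a moduli space of homotopy types or of fibrations, and which spaces can be classifying spaces \cite[\S\S1.3, 9.4]{SS}. We show that in both questions there is no constraint beyond the evident ones.

The ground field is $\Q$, and algebras are graded commutative. Readers interested only in classifying spaces may omit \S\S5 and 6.

\subsection{Background}

Let $H\ne\Q$ be a simply connected algebra of finite dimension. A \emph{marked} space is a simply connected rational space $X$ with an isomorphism $H\cong H^*(X)$. The main theorem of \cite{SS} identifies the marked homotopy types with the orbits of a unipotent group $G$ on the rational points of a cone $V$. Dividing further by $R=\Aut H$ forgets the marking. The structure so obtained is of the following kind.

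\begin{definition}
A \textbf{conical datum} consists of a linear algebraic group $\Gamma=G\rtimes R$ with $G$ unipotent, an affine $\Gamma$-scheme $V$ of finite type, and a nontrivial central cocharacter $\lambda:\Gm\to R$. We require that $\lambda$ have positive weights on $\operatorname{Lie}G$ and contract $V$ to a point. The latter means that $\mathcal O(V)=\bigoplus_{w\ge0}O_w$, where $O_0=\Q$ and $\lambda(t)$ acts on $O_w$ by $t^{-w}$.
\end{definition}

The group $G$ need not fix the vertex, and $V$ need not be reduced. For a $\Q$-algebra $k$, let $\MM_H(k)$ be the groupoid of marked homotopy types over $k$, as recalled in \S2.

\begin{main}\label{main}
For every conical datum there is a finite dimensional, simply connected, evenly graded algebra $H$ with $\Aut H\cong R$ such that $\MM_H(k)$ is equivalent to the action groupoid of $G(k)$ on $V(k)$, naturally in $k$ and equivariantly for $R(k)$.
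\end{main}

\begin{corollary}\label{cor}
The rational homotopy types with cohomology $H$ correspond bijectively to the orbits of $\Gamma(\Q)$ on $V(\Q)$. The group of homotopy classes of self-equivalences of the space corresponding to $x$ is the stabilizer of $x$ in $\Gamma(\Q)$.
\end{corollary}

\subsection{Control by dg Lie algebras}

The moduli problem is controlled by a dg Lie algebra $L_H$ of derivations of the Quillen model of $H$. It carries a second grading by positive \emph{weights}. Call a weight preserving map an \emph{$n$-equivalence} if it is an isomorphism on $H^i$ for $|i|\le n$. The Main Theorem follows from a statement about $L_H$ itself.

\begin{mainr}\label{real}
Let $\g=\bigoplus_{w\ge1}\g_w$ be a finite dimensional weighted dg Lie algebra, and let $n\ge2$.
\begin{enumerate}
\item[(a)] Suppose that $\g^i_w=0$ unless $w+i\ge1$. There are an $n$-connected finite dimensional algebra $H$ and a weighted dg Lie subalgebra $\fD\subset L_H$ such that $\fD$ is quasi-isomorphic to $\g$, weights included, and $\fD^i=L_H^i$ for $|i|\le n+1$.
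\item[(b)] Suppose instead that a linear algebraic group $R$ acts on $\g$, and that $R$ has a nontrivial central cocharacter $\lambda$ acting on $\g_w$ by $t^w$. There is an $n$-connected, finite dimensional, evenly graded algebra $H$ with $\Aut H\cong R$ such that, after all weights of $\g$ are multiplied by a positive integer, $\g$ and $L_H$ are joined by a chain of $R$-equivariant $n$-equivalences.
\end{enumerate}
\end{mainr}

Conversely, for any $H\neq\Q$, the quotient of $L_H$ by its part of sufficiently high weight is $n$-equivalent to $L_H$ and satisfies the hypothesis of (b) with $R=\Aut H$. So (b) describes exactly what can occur in a finite range of degrees, up to the scale of the weights.

\subsection{Applications}

Every projective scheme parametrizes the non-formal homotopy types with some fixed cohomology. Every linear algebraic group gives the group of self-equivalences of a finite rational complex (\S6).

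In negative degrees, $L_H$ and its twists describe classifying spaces. Write $\aut(X)$ for the monoid of self-equivalences of $X$ and $\aut_1(X)$ for its identity component. If $X$ is allowed to be an infinite complex, the bound $n$ can be removed.

\begin{mainc}\label{baut}
For every simply connected rational space $Y$ of finite type there is a simply connected rational space $X$ of finite type with $B\aut_1(X)\simeq Y$. One may take $X$ as highly connected as desired.
\end{mainc}

It follows that every quotient $V/G$ is also a moduli space of fibrations (Corollary \ref{fib}).

\subsection{Outline}

In \S2 we recall the models. In \S3 we find $\g$ inside the homotopy Lie algebra of a formal space. In \S4 we make it act on a wedge, by an analogue of the partial conjugations of a free product of groups, and prove Theorem \ref{real}(a). In \S5 we cut down the automorphism group and prove (b). The Main Theorem and examples are in \S6, and fibrations are in \S7.

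Moduli of rational homotopy types were computed for particular algebras by F\'elix \cite{Fe}, in \cite[\S8]{SS}, and by Shiga and Yamaguchi \cite{SY}. The direct theorem was extended by Blanc \cite{Bl} and by F\'elix, Fuentes and Murillo \cite{FFM}. We know of no earlier general converse. Our results are in the spirit of Vakil's ``Murphy's law'' \cite{Va}, which realizes singularities up to smooth equivalence, and of Anick's encoding of Diophantine equations in loop space homology \cite{An}.

Sullivan \cite{Su} and Wilkerson \cite{Wi} proved that the self-equivalences of a finite rational complex form an algebraic group. Costoya and Viruel realized by rational spaces all finite groups \cite{CV1} and a class of orthogonal groups \cite{CV2}. Our use of stabilizers of tensors in \S5 follows Gordeev and Popov \cite{GP} and Milne \cite{Mi}, who realized algebraic groups by nonassociative algebras.

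The question answered by Theorem \ref{baut} is due to Schlessinger; see \cite[p.~519]{FHT}. Lupton and Smith \cite{LS} realized some families of spaces. They also showed that $\mathbf CP^2$ and $S^4$ cannot be realized by an $X$ with finite dimensional total homotopy. Bai, Liu and Zha \cite{BLZ} extended this obstruction to all even spheres, and announced that even spheres are realized when the restriction on $X$ is dropped.

\section{Models and weighted dg Lie algebras}

Differentials raise degree by one, and signs are governed by degree alone. A bar denotes an augmentation ideal and ${}^\vee$ a dual.

\subsection{Weights}

A \textbf{weighted} dg Lie algebra is a dg Lie algebra $L=\bigoplus_{w\ge1}L_w$, finite dimensional in each degree, whose bracket adds weights and whose differential preserves them. For a Maurer--Cartan element $p$, write $L^{(p)}$ for $L$ with differential $d+\ad p$.

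Let $\MM_L(k)$ be the groupoid whose objects are the Maurer--Cartan elements of $L\otimes k$. Its morphisms out of $p$ are the gauge transformations in $\exp(L^0\otimes k)$, modulo exponentials of boundaries of $(L\otimes k)^{(p)}$.

\begin{lemma}\label{GM}
An $n$-equivalence $f:L\to L'$ with $n\ge2$ induces equivalences $\MM_L(k)\to\MM_{L'}(k)$. If $f$ is a quasi-isomorphism, so is $L^{(p)}\to L'^{(fp)}$ for each $p$.
\end{lemma}

\begin{proof}
A weight preserving map which is onto on $H^0$, bijective on $H^1$ and injective on $H^2$ is bijective on gauge classes \cite[\S5]{SS}, \cite{GM}. Apply this to $f\otimes k$. The weight filtration is finite in each degree, so the cone of the twisted map is acyclic in each degree in which the cone of $f$ is. This proves the last statement. It also shows that $f$ is bijective on the automorphism groups $\exp H^0((L\otimes k)^{(p)})$.
\end{proof}

\subsection{Quillen's functor}

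A \textbf{multigraded} dg algebra is a dg algebra $C=\bigoplus_{\alpha\in\N^r}C_\alpha$ with $C_0=\Q$, in which each $C_\alpha$ is a finite dimensional subcomplex. We write $|\alpha|$ for the sum of the absolute values of the coordinates of $\alpha$.

Let $\LL(C)$ be the free Lie algebra on \emph{letters} $c^\vee$ dual to a homogeneous basis of $\bar C$. The letter $c^\vee$ has degree $1-\deg c$, and we assign it the multidegree of $c$. The differential is determined by requiring $\sum c\otimes c^\vee$ to be a Maurer--Cartan element. We use three standard facts \cite[Appendix B]{Q1}, \cite[Ch.~11]{LV}; the multigrading takes the place of simple connectivity.
\begin{enumerate}
\item[(Q1)] If $M\to C$ is a quasi-isomorphism and $M$ is free as an algebra, then $H(\LL(C))$ is, up to a shift, naturally dual to the cohomology of $\bar M/\bar M^2$. In particular $\LL$ preserves quasi-isomorphisms.
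\item[(Q2)] For a finite dimensional weighted $\g$ with Chevalley--Eilenberg algebra $C^*(\g)$, the natural map $\LL(C^*(\g))\to\g$ is a quasi-isomorphism.
\item[(Q3)] $\LL(C\times_\Q C')$ is the free product of $\LL(C)$ and $\LL(C')$.
\end{enumerate}

\subsection{The controlling algebra}

Let $H$ be finite dimensional and simply connected, with zero differential. The derivations of $\LL(H)$ are the Harrison cochains of $H$ with values in $\bar H$. A derivation sending $h^\vee$ to a bracket of $h_1^\vee,\dots,h_p^\vee$ has \emph{arity} $p$, and its weight $w$ and degree $i$ are
\begin{equation}\label{arity}
w=\sum_j\deg h_j-\deg h,\qquad i=p-1-w.
\end{equation}
Let $L_H$ consist of the derivations of positive weight, called weight decreasing in \cite{SS}. It contains all derivations of negative degree. The automorphism acting on $H^d$ by $t^{-d}$ acts in weight $w$ by $t^w$.

Put $\MM_H=\MM_{L_H}$. Sending $p$ to the space with Quillen model $(\LL(H),d+p)$ identifies $\MM_H(\Q)$ with the groupoid of marked spaces and homotopy classes of marking preserving equivalences \cite[\S4]{SS}, \cite{FFM}. Adjoining the action of $(\Aut H)(\Q)$ gives all equivalences. Hence Corollary \ref{cor} follows from Theorem \ref{main}.

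\section{Removing the differential}

Write $w(\alpha)$ for the first coordinate of a multidegree $\alpha$.

\begin{proposition}\label{ray}
Let $\g$ be as in Theorem \ref{real}(a), with weights at most $m$, where $m\ge1$. There are a finite dimensional multigraded algebra $A$ with zero differential and a multidegree $\rho$ with $w(\rho)=1$ such that $A_\alpha$ is concentrated in degree $w(\alpha)$ and
$$\fa=\bigoplus_{w=1}^m\LL(A)_{w\rho}$$
is joined to $\g$ by a chain of weighted quasi-isomorphisms. Here brackets of weight greater than $m$ are set equal to zero. An algebraic group acting on $\g$ and preserving weights acts on $A$ and on the chain. If $K$ divides all weights of $\g$, then $K$ divides all degrees of $A$.
\end{proposition}

Say that $C$ has \emph{amplitude at most $q$} if each $H(C_\alpha)$ lies in degrees between $w(\alpha)-q$ and $w(\alpha)$. A Rees construction lowers the amplitude at the cost of one more grading.

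\begin{lemma}\label{rees}
Let $C$ be $\N^r$-graded, of amplitude at most $q$, with $q\ge1$. There is an $\N^{r+1}$-graded $C'$ of amplitude at most $q-1$, functorial in $C$, with natural quasi-isomorphisms $\LL(C)_\alpha\to\LL(C')_{(\alpha,|\alpha|)}$ compatible with brackets.
\end{lemma}

\begin{proof}
For $\alpha\ne0$, let $Z_\alpha\subset C_\alpha$ be the space of cocycles of degree $w(\alpha)$. Let $\Omega_{\le l}\subset\Q[t,dt]$ consist of the forms of polynomial degree at most $l$, where $t$ and $dt$ both count one. Put
$$E_\alpha=\{\gamma\in C_\alpha\otimes\Omega_{\le|\alpha|}:\gamma(0)\in Z_\alpha\}.$$
These spaces form a dg algebra $E$ without unit. Evaluation at $0$ is a quasi-isomorphism $E_\alpha\to Z_\alpha$. Evaluation at $1$ is a surjection $E\to\bar C$, which is onto on cohomology in degree $w(\alpha)$. Let $D$ be its kernel. By the long exact sequence, $H(D_\alpha)$ lies in degrees between $w(\alpha)-q+1$ and $w(\alpha)$.

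Take $x$ of degree $0$ and multidegree $(0,1)\in\N^r\times\N$, and set
$$C'=\Q[x]\oplus\bigoplus_{\alpha\ne0}\Bigl(\bigoplus_{0\le a<|\alpha|}D_\alpha x^a\oplus\bigoplus_{a\ge|\alpha|}E_\alpha x^a\Bigr).$$
This is a subalgebra of $(\Q\oplus E)[x]$, because $D$ is an ideal. It has amplitude at most $q-1$. Moreover
$$C'/xC'=(\Q\oplus D)\times_\Q C,$$
where $D_\alpha$ has multidegree $(\alpha,0)$ and $C_\alpha=E_\alpha/D_\alpha$ has multidegree $(\alpha,|\alpha|)$. Indeed, $D_\alpha\cdot E_\beta x^{|\beta|}\subset D_{\alpha+\beta}x^{|\beta|}\subset xC'$.

A bracket involving a letter from $D$ has multidegree $(\alpha,a)$ with $a<|\alpha|$. So (Q3) gives $\LL(C'/xC')_{(\alpha,|\alpha|)}=\LL(C)_\alpha$.

Finally, choose a free model $M\to C'$ having $x$ among its generators. Multiplication by $x$ is injective on $M$ and on $C'$, so $M/xM$ is a free model of $C'/xC'$. By (Q1), the map $\LL(C'/xC')\to\LL(C')$ is a quasi-isomorphism in every multidegree except $(0,1)$.
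\end{proof}

\begin{proof}[Proof of Proposition \ref{ray}]
Start with $\rho=1$ and with the quotient $C$ of $C^*(\g)$ by its part of weight greater than $m$. The generators dual to $\g^i_w$ have degree $1-i\le w$, so $C$ has finite amplitude. By (Q2), $\bigoplus_{w\le m}\LL(C)_w\to\g$ is a quasi-isomorphism.

Apply Lemma \ref{rees} repeatedly, each time replacing $\rho$ by $(\rho,|\rho|)$, until the amplitude is $0$. Now the elements of degree less than $w(\alpha)$ and the cocycles of degree $w(\alpha)$ span a dg subalgebra, which maps quasi-isomorphically to both $C$ and $H(C)$. Let $A$ be the quotient of $H(C)$ by its part with $|\alpha|>m|\rho|$. This last step does not affect $\fa$.

Every step is functorial. Each new variable $x$ has $w=0$, which gives the assertion about divisibility.
\end{proof}

\section{Derivations of a wedge: proof of the Realization Theorem, part (a)}

\subsection{Partial conjugation}

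Keep $A$, $\rho$ and $\fa$ as above, and put $l=m|\rho|+2$. Define
$$P=\Q[u,v]/(u^{m+1},v^{l+1}),\qquad W=\Q\oplus vP,\qquad H^\flat=A\times_\Q W.$$
For the present, $u$ and $v$ have degree $0$. Their multidegrees are $(\rho,0)$ and $(0,1)$ in $\N^r\times\N$.

Let $\fK\subset\LL(H^\flat)=\LL(A)*\LL(W)$ be the dg ideal spanned by the brackets containing an $A$-letter. Let $\fD$ be the dg Lie algebra of derivations which preserve multidegree and have positive weight in the sense of (\ref{arity}).

Suppose that a derivation preserves multidegree. It takes an $A$-letter to brackets of $A$-letters, and this component has weight zero. If it takes a $W$-letter to a bracket, the multidegrees of the $A$-letters in that bracket add up to $w\rho$ with $0\le w\le m$, and the weight is $w$. So $\fD$ consists of the multidegree preserving derivations which kill $\LL(A)$ and take $W$-letters into $\fK$.

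Let $\tau=\sum h\otimes h^\vee$, summed over the monomials of $\bar W$. Then $\theta\mapsto(1\otimes\theta)\tau$ identifies $\fD$, up to a shift, with $(\bar W\otimes\fK)_0$ under the differential $d+\ad\tau$. The subscript means that the two tensor factors have equal multidegree.

For $a\in\LL(A)_{w\rho}$ put $\tilde a=u^w\otimes a$, and define $\psi(a)\in\fD$ by
$$\psi(a)\tau=-[\tilde a,\tau].$$
We have $\psi(a)\psi(b)\tau=(-1)^{\deg a\deg b}[\tilde b,[\tilde a,\tau]]$, so $\psi$ preserves brackets by the Jacobi identity. The equation $(d+\ad\tau)^2\tilde a=0$ shows that $\psi$ commutes with the differentials.

\begin{proposition}\label{psi}
The map $\psi:\fa\to\fD$ is a weighted quasi-isomorphism.
\end{proposition}

\begin{proof}
With the differential $d+\ad\tau$ there is an exact sequence
$$0\to(\bar W\otimes\fK)_0\to(P\otimes\fK)_0\to(P/vP\otimes\fK)_0\to0.$$
Only $A$-letters occur in the last term, which is therefore $\fa$. The connecting map is $\psi$ up to sign. We must show that $(P\otimes\fK)_0$ is acyclic.

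By the Poincar\'e--Birkhoff--Witt theorem, $\LL(H^\flat)$ is a retract of the tensor algebra on the letters, as a dg module under the adjoint action. The retraction takes the span $\mathfrak T$ of the words containing an $A$-letter onto $\fK$. So it suffices to show that $(P\otimes\mathfrak T)_0$ is acyclic.

Call the letters $(v^p)^\vee$ \emph{plain} and all other letters \emph{special}. A word occurring in $(P\otimes\mathfrak T)_0$ has $s$ special letters, with $1\le s\le m|\rho|=l-2$. Filter by $s$. The associated graded differential consists of the terms of $d$ which split a plain letter off a $W$-letter, together with the commutator with $\sum v^p\otimes(v^p)^\vee$. It preserves the power of $u$ in the coefficient. It also preserves the sequence of special letters, apart from their exponents of $v$.

Fix these data and put $S=\Q[v]$. To the $j$th special letter attach an $S$-bimodule $M_j$, namely $\Q$ for an $A$-letter and $vS$ for a $W$-letter. Up to a shift, the corresponding summand of the associated graded complex is the part of $v$-degree zero of
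$$\Hom_{S\otimes S}\bigl(B\otimes_SM_1\otimes_SB\otimes_S\cdots\otimes_SM_s\otimes_SB,\ S/v^{l+1}\bigr),$$
where $B$ is the normalized bar resolution of $S$. The truncation of $W$ at $v^{l+1}$ does not affect the words, since their total $v$-degree equals that of the coefficient.

The first argument is a free bimodule resolution of $M=M_1\otimes^{\mathbf L}_S\cdots\otimes^{\mathbf L}_SM_s$. At least one $M_j$ is $\Q$. Tensoring with $vS$ raises $v$-degree by one, and $\operatorname{Tor}^S(\Q,\Q)$ lies in $v$-degrees $0$ and $1$. Hence the homology of $M$ is finite dimensional and lies in $v$-degrees between $0$ and $s$. It is an iterated extension of copies of $\Q$ in those $v$-degrees.

The Koszul complex shows that $\operatorname{Ext}_{S\otimes S}(\Q,S/v^{l+1})$ lies in $v$-degrees $l$, $l-1$, $-1$ and $-2$. Subtracting an integer between $0$ and $l-2$ from one of these never gives zero. So each summand is acyclic.
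\end{proof}

\subsection{Choice of degrees}\label{degrees}

Let $c$ bound both the degrees and the norms $|\alpha|$ occurring in $H^\flat$. Choose a linear map $\varphi:\Z^{r+1}\to\Z$ which takes the basis vectors into an interval $[\mu,2\mu]$ with $\mu\ge1$, and which vanishes on no nonzero vector of norm at most $3c$. For example, round off a large multiple of a vector whose entries lie in $(1,2)$ and are linearly independent over $\Q$.

For a large even integer $N$, let $H_0$ be $H^\flat$ with the degree in multidegree $\alpha$ raised by $N\varphi(\alpha)$. The algebra $H_0$ is $(N-1)$-connected, and distinct multidegrees lie in distinct degrees. Signs are unchanged, and a derivation preserving multidegree keeps its degree and weight. Thus $\fD\subset L_{H_0}$.

Consider a derivation taking one letter to a bracket of letters of multidegrees $\alpha^{(1)},\dots,\alpha^{(p)}$. Its new degree is at most
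$$c+2N\mu c-(N\mu-1)\sum_j|\alpha^{(j)}|.$$
If the new degree lies in $[-n-1,n+1]$ and $N$ is large, then $\sum|\alpha^{(j)}|\le2c$. So the old degree is bounded independently of $N$, and the derivation changes multidegree by a vector $\beta$ with $|\beta|\le3c$. The two degrees differ by $\pm N\varphi(\beta)$, which forces $\beta=0$.

Therefore $\fD^i=L^i_{H_0}$ for $|i|\le n+1$. With Propositions \ref{ray} and \ref{psi}, this proves Theorem \ref{real}(a), with $H=H_0$. \qed

\begin{example}
Let $\g=\Q$ in degree $1$ and weight $1$. One application of Lemma \ref{rees} gives a truncation of $\Q[x]\otimes\Lambda(y)/(xy)$, and $\fa$ is spanned by $[x^\vee,y^\vee]$. The corresponding perturbation attaches the cell $uv$ along the Whitehead product $[[x,y],v]$, and adjusts the higher cells $uv^p$ in the same way.
\end{example}

\section{Prescribing the automorphism group: proof of part (b)}

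We adjoin to $H_0$ generators of high degree. Their relations will be preserved only by $R$, and their degrees will be chosen so that no new deformations appear.

\subsection{Preparation}

Choose a character $\chi$ of $R$ with $\chi(\lambda(t))=t^{-e}$, $e>0$. The determinant of a nontrivial weight space of $\lambda$ in some representation, or its inverse, will do.

We may assume that $R$ acts faithfully on $H(\g)$. To arrange this, add to $\g$ an abelian summand $U\otimes(\chi^{-j}\oplus\chi^{-j-1})$ in degree $n+2$, with $U$ faithful and $j$ large.

Multiply the weights by an even integer $K\ge n+7$, so large that the hypothesis of (a) holds, and put $\kappa=Ke$. Construct $H^\flat$ and $H_0$, with $N$ a large multiple of $\kappa$. All degrees are multiples of $K$. The group $R$ acts faithfully on $A$, and we let it act trivially on $W$. In what follows, all implied constants are independent of $N$.

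Let $E_\alpha$ now denote the nonzero multihomogeneous components of $\bar H^\flat$. Put
$$\hat G=\prod_\alpha GL(E_\alpha)\times\Gm,$$
and let $\eta$ be the character given by the last factor. Embed $R$ in $\hat G$ by its action on the $E_\alpha$ and by $\chi$.

For a finite sequence $\sigma$ of multidegrees, let $E_\sigma$ be the tensor product of the corresponding $E_\alpha$. A \textbf{block of type $\sigma$} is a $\hat G$-module $E_\sigma\otimes\eta^j$. Blocks of empty type are \emph{lines}. A block has \emph{degree} $d$ if $\lambda(t)$ acts on it by $t^{-d/K}$. Thus $\eta$ has degree $\kappa$, and a block is determined by its type and degree.

We regard the component $(H_0)_\alpha$ as the block $E_\alpha\otimes\eta^{N\varphi(\alpha)/\kappa}$, which has the correct degree. Then $R$ acts on $H_0$ by algebra automorphisms. The twist by $\eta$ does not change its action on $\fD$.

By Chevalley's theorem, $R$ is the stabilizer of a line in a representation of $\hat G$. After twisting by determinants, that representation embeds in a sum of blocks. So $R$ is the stabilizer of the line spanned by a vector
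$$\xi_1+\dots+\xi_q\in U_1\oplus\dots\oplus U_q,$$
where the $U_i$ are blocks and each $\xi_i\ne0$. Since $\lambda$ fixes this line, the $U_i$ all have the same degree. These data do not depend on $N$. Call a type \emph{relevant} if it is empty, has length one, or is an initial segment of the type of some $U_i$.

\subsection{Generators and relations}

Fix an integer multiple $\Delta$ of $N$ which exceeds the top degree of $H_0$, with $\Delta/N$ independent of $N$. Call an integer \emph{safe} if its distance from $N\Z$ exceeds $N^{1/4}$. The positive degrees of $H_0$ are at least $N$, and they lie within $O(1)$ of $N\Z$.

The space $F$ of new generators will be a sum of blocks with degrees in $[\Delta,2\Delta)$. The blocks are of three sorts.

\emph{The ruler.} Put $b=\lfloor\sqrt{N/10\kappa}\rfloor$ and $J=\{0,1,\dots,b\}\cup\{2b,3b,\dots,b^2\}$. Every integer of absolute value at most $b^2$ is a difference of two elements of $J$. Take lines $y_s$, for $s\in J$, of degree $a_0+\kappa s$, where $a_0$ is a multiple of $\kappa$ within $\kappa$ of $\Delta+N/4$.

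\emph{The ladders.} Divide $[\Delta,2\Delta)$ into intervals of length $N/50$. For each relevant type, take one block of that type with degree in each interval.

\emph{Auxiliary blocks.} Each instance of (R1)--(R4) below is given its own blocks, whose degrees make the relation homogeneous. The letter $z$ always denotes a line, with its standard basis vector. To \emph{identify} two copies of the same block is to impose the relations equating corresponding elements.

\begin{enumerate}
\item[(R0)] For each type $\sigma$ and each integer $d$, identify all the products $F'y_s$ of degree $d$ in which $F'$ is one of the generating blocks of type $\sigma$.
\item[(R1)] Impose $z^3=z'z''$.
\item[(R2)] For each $\alpha$, identify $F'z$ with $(H_0)_\alpha z'z''$, where $F'$ has type $(\alpha)$.
\item[(R3)] For each relevant type $(\sigma,\alpha)$ with $\sigma$ nonempty, identify $F'F''$ with $F'''z$, where $F',F'',F'''$ have types $\sigma$, $(\alpha)$ and $(\sigma,\alpha)$.
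\item[(R4)] Impose $\sum_i\xi_iz_i=0$, where $\xi_i$ is placed in a generating block of the same type as $U_i$.
\end{enumerate}

\begin{lemma}\label{safe}
For large $N$ the degrees can be chosen as follows. Each degree of a generating block is safe, and so is each sum of two such degrees, equal or not. The difference of the degrees of two distinct blocks is safe unless both belong to the ruler.
\end{lemma}

\begin{proof}
Modulo $N$, the ruler degrees lie in $[0.24N,0.36N]$ and their sums lie in $[0.48N,0.72N]$, so these are safe. The ruler has $O(N^{1/2})$ blocks, and there are $O(1)$ other blocks. An interval of length $O(N)$ contains $O(N^{1/4})$ unsafe integers. So the blocks already chosen exclude only $O(N^{3/4})$ values for a new degree. This lets us choose the ladders one block at a time.

Now take one instance of (R1)--(R4). The degrees of its blocks are subject to the linear equations expressing homogeneity and to congruences modulo $\kappa$, which are compatible. If the equations leave $\nu$ free parameters, the number of solutions in $[\Delta,2\Delta)$ is at least a positive constant times $N^\nu$. No single degree is constant on the space of solutions, and no sum or difference of the degrees of two distinct blocks is constant there. So only $O(N^{\nu-1/4})$ solutions are excluded.
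\end{proof}

Let $H=(H_0\otimes\Sym F)/I$. Here $I$ is the $H_0$-span of the relations (R0)--(R4) and of all monomials of length at least three in $F$ other than the $z^3$ of (R1). Since the square of that $z$ occurs in no relation, $I$ is an ideal. The group $R$ preserves $I$ and so acts on $H$. The action is faithful, since the ruler detects $\chi$ and $R$ is faithful on $A$.

Distinct instances of the relations involve disjoint sets of products of blocks. Each instance can be solved for some of its monomials in terms of the others; in (R2) one solves for $F'z$. So $H$ is a free $H_0$-module. The positive degrees of the fibre $H'=H/\bar H_0H$ are safe and lie in $[\Delta,4\Delta)$. All degrees of $H$ are multiples of $K$ and are less than $5\Delta$.

\subsection{Automorphisms}

\begin{proposition}
The map $R\to\Aut H$ is an isomorphism.
\end{proposition}

\begin{proof}
In characteristic zero it is enough to prove surjectivity on $\bar\Q$-points. Let $\theta$ be an automorphism.

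The part of $H$ in degrees below $\Delta$ is $H_0$. By Lemma \ref{safe}, no difference of degrees of generating blocks is a positive degree of $H_0$. Hence each generating block is the whole of $H$ in its degree. So $\theta$ preserves $H_0$ and each block, and it lifts to an automorphism of $H_0\otimes\Sym F$ preserving $I$. Intersecting $I$ with the $H_0$-span of the products involved in one instance of the relations, and taking the part of lowest degree, we see that $\theta$ preserves the span of that instance.

Let $\theta$ multiply $y_s$ by $c_s$. By (R0), $c_sc_0=c_{s-1}c_1$ for $1\le s\le b$, and $c_{jb}c_0=c_{(j-1)b}c_b$ for $1\le j\le b$. Hence $c_s=c_0t^s$, where $t=c_1/c_0$.

Take two generating blocks $E_\sigma\otimes\eta^j$ and $E_\sigma\otimes\eta^{j'}$ with $|j-j'|\le b^2$, and write $j'-j=s-s'$ with $s,s'\in J$. Relation (R0) identifies the product of the first block and $y_s$ with the product of the second and $y_{s'}$. So the action of $\theta$ on the second block is $t^{j'-j}$ times its action on the first. The ladder joins any two blocks of type $\sigma$ by such steps. Thus there is $\theta_\sigma\in GL(E_\sigma)$ such that $\theta$ acts on every generating block $E_\sigma\otimes\eta^j$ by $t^j\theta_\sigma$.

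Relation (R1) gives $\theta_\emptyset^3=\theta_\emptyset^2$, so $\theta_\emptyset=1$. Put $\gamma=((\theta_{(\alpha)})_\alpha,t)\in\hat G$. By (R2), $\theta$ acts on $H_0$ as $\gamma$ does. By (R3) and induction on the length of the type, $\theta$ acts on every generating block as $\gamma$ does. By (R4), $\gamma$ stabilizes the line spanned by $\sum\xi_i$. Hence $\gamma\in R$.
\end{proof}

\subsection{Comparison of controlling algebras}

Let $L'\subset L_H$ be the dg Lie subalgebra of cochains which take tuples from $\bar H_0$ into $\bar H_0$. There are $R$-equivariant maps
$$L_{H_0}\longleftarrow L'\longrightarrow L_H.$$
The first is surjective and the second is injective. We show that both are $n$-equivalences.

The cokernel of $L'\to L_H$ consists of cochains on $H_0$ with values in $H/H_0$. Suppose that such a cochain has degree $i$ with $|i|\le n+2$. Its inputs have degree at least $N$ and its output has degree less than $5\Delta$, so its arity is $O(1)$. The degree of its output is a safe integer plus a degree of $H_0$. Therefore $i$ lies within $O(1)$ of a safe integer modulo $N$, which is impossible for large $N$. So the cokernel vanishes in these degrees.

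The kernel of $L'\to L_{H_0}$ is the positive weight part of the relative Harrison complex of $H$ over $H_0$, with values in $\bar H$. This complex computes the Andr\'e--Quillen cohomology of $H$ over $H_0$. Filter $\bar H$ by submodules whose successive quotients $M$ are killed by $\bar H_0$. Since $H$ is flat over $H_0$, base change \cite{Q2} identifies the relative cohomology with values in $M$ with the Harrison cohomology of $H'$ with values in $M$.

Consider a cochain on $H'$ with values in $M$, of positive weight $w$ and degree $i\ge-n-2$. Since $K$ divides $w$, its arity is $p=w+i+1\ge6$. Its output has degree at least
$$p\Delta-w=p(\Delta-1)+i+1\ge5\Delta,$$
so the cochain is zero. Thus the kernel is acyclic in degrees $\ge-n-2$.

Together with the equivariant chain from $\g$ to $L_{H_0}$, this proves Theorem \ref{real}(b). \qed

\section{Moduli spaces and examples}

\subsection{Proof of the Main Theorem}\label{pfmain}

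Take a conical datum, and put $O=\mathcal O(V)$ and $\mathfrak n=\operatorname{Lie}G$. Choose $m\geq 1$ bounding the weights of $\mathfrak n$ and those of a finite set of generators and relations for $O$.

Let $\mathfrak f$ be the free Lie algebra on the graded dual $O^\vee$, placed in degree $1$, with differential dual to the multiplication of $O$. The Maurer--Cartan equation for $p\in\mathfrak f^1$ reads $p(ab)=p(a)p(b)$. The Lie algebra $\mathfrak n$ acts on $\mathfrak f$. The augmentation $\epsilon\in O^\vee$ is a Maurer--Cartan element of weight zero, fixed by $R$.

Let $\g$ be the positive weight part of $(\mathfrak n\ltimes\mathfrak f,\ d+\ad\epsilon)$, modulo weights greater than $m$ and degrees greater than $2$. It is finite dimensional, $R$ acts on it, $\g^{-1}=0$ and $\g^0=\mathfrak n$.

An element $p'\in\g^1\otimes k$ is Maurer--Cartan exactly when $\epsilon+p'$ is multiplicative in weights at most $m$. By the choice of $m$, this says that $\epsilon+p'$ is a point of $V(k)$. The gauge action is the given action of $G(k)$ on $\epsilon+p'$. So $\MM_\g(k)$ is the action groupoid. Theorem \ref{real}(b) and Lemma \ref{GM} complete the proof. \qed

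\subsection{Examples}

\begin{example}[Cones]
Take $G=1$. Every conical affine scheme of finite type is then a fine moduli space of marked homotopy types. Using part (a) of Theorem \ref{real} in place of (b), one realizes any $V/G$ with its given weights as well.
\end{example}

\begin{example}[Projective schemes]
Let $V$ be the cone on a projective scheme $Z$, with $\Gamma=\Gm$. The non-formal homotopy types with cohomology $H$ correspond to the points of $Z(\Q)$. In particular, $H$ is intrinsically formal if and only if $Z$ has no rational point.
\end{example}

\begin{example}[Arbitrary quotients]
Let a linear algebraic group $\Gamma_0$ act on a nonempty affine scheme $Z$ of finite type, with no condition on weights. Choose a finite dimensional submodule $E\subset\mathcal O(Z)$ which contains $1$ and generates $\mathcal O(Z)$. Put $\mathcal O(V)=\bigoplus_wE^wt^w$, $G=1$ and $R=\Gamma_0\times\Gm$. The open set $t\ne0$ in $V$ is $Z\times\Gm$. Hence the quotient of $Z$ by $\Gamma_0$, with its stabilizers, is an open part of a moduli space of rational homotopy types.
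\end{example}

Taking $Z$ to be a point gives a converse to the theorem of Sullivan and Wilkerson.

\begin{corollary}
For every linear algebraic group $\Gamma_0$ over $\Q$ there is a simply connected rational space with finite dimensional cohomology whose group of homotopy classes of self-equivalences is $\Gamma_0(\Q)$.
\end{corollary}

\section{Classifying spaces of rational fibrations}

We now work in the $\infty$-category of spaces \cite{Lu}, so fibres, fibre products and limits are the homotopical ones. Fibrations with fibre $\Phi$ are classified by $B\aut(\Phi)$, and those with a section by $B\aut_*(\Phi)$. Write $P_N$ for the $N$th Postnikov section. Call a space \textbf{small} if it is simply connected and rational and its total homotopy is finite dimensional.

\subsection{Approximation}

\begin{lemma}\label{approx}
Let $T$ be small and let $N\ge2$. There are an $N$-connected small space $\Phi$ and a map $T\to B\aut_*(\Phi)$ whose composite to $B\aut(\Phi)$ is an isomorphism on $\pi_j$ for $2\le j\le N$.
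\end{lemma}

It is important below that the map is defined on all of $T$, and not merely on a skeleton.

\begin{proof}
Let $(\mathbf L,\partial)$ be the minimal Quillen model of $T$, which lies in negative degrees. Take $m=2N+4$. Let $\fh$ be the quotient of $\mathbf L$ by the span of the brackets whose length $\ell$ and degree $i$ satisfy $\ell-i>m$. This span is an ideal. It is stable under $\partial$, which raises $i$ by one and $\ell$ by at least one. The quotient is finite dimensional, and it agrees with $\mathbf L$ in degrees $\ge-N-2$.

Give brackets of length $\ell$ the weight $m\ell$. Let $\mathfrak d$ consist of the derivations of the graded Lie algebra $\fh$ having positive degree and positive weight. Then $\g=\mathfrak d\ltimes\fh$, with zero differential, satisfies the hypothesis of Theorem \ref{real}(a). The element $\partial\in\mathfrak d^1$ is Maurer--Cartan. We have a map of dg Lie algebras $(\mathbf L,\partial)\to\g^{(\partial)}$ which is bijective in degrees from $-N-2$ to $0$.

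Apply Theorem \ref{real}(a) with $n=N+2$. By Lemma \ref{GM} there is a Maurer--Cartan element $p\in\fD$ such that $\g^{(\partial)}$ is quasi-isomorphic to $\fD^{(p)}\subset L_H^{(p)}$. Let $\Phi_0$ be the rational space with Quillen model $(\LL(H),d+p)$. The derivations of this model of degree less than $-1$, together with the cycles of degree $-1$, form a Lie model for the universal cover of $B\aut_*(\Phi_0)$ \cite[Ch.~VII]{Ta}, \cite{BS}. Truncating our chain of maps in the same way, we obtain a map $T\to B\aut_*(\Phi_0)$ which is an isomorphism on $\pi_j$ for $2\le j\le N$.

Let $h$ be the top degree of $H$ and put $\Phi=P_{h+N+1}\Phi_0$. By obstruction theory, $B\aut_*(\Phi_0)\to B\aut_*(\Phi)$ is an isomorphism on $\pi_j$ in this range. So is $B\aut_*(\Phi)\to B\aut(\Phi)$, whose fibre $\Phi$ is $N$-connected.
\end{proof}

\subsection{Transversals}

For a map $f:X\to T$, let $B_f=B\aut_T(X)$ be the moduli space of spaces over $T$ which are equivalent to $f$. It is connected, and it has a forgetful map to $B\aut(X)$. For $T'\to T$, the map from the moduli of all spaces over $T'$ to the moduli of all spaces over $T$ has fibre $\Map_T(W,T')$ over $W\to T$.

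A \textbf{transversal} to $f$ is a map $s:S\to T$ such that $X\times_TS$ is contractible. For every $W\to T$ in $B_f$, the space $W\times_TS$ is then a contractible space over $S$, that is, a point of $S$. This defines a map $\ev:B_f\to S$.

Fix $Y$ as in Theorem \ref{baut} and write $Y_k=P_kY$.

\begin{definition}
A \textbf{$k$-stage} consists of a map $f:X\to T$ of small spaces, a transversal $s:S\to T$, and a map $r:S\to Y_k$ such that $r\circ\ev:B_f\to Y_k$ is an equivalence.
\end{definition}

Taking all the spaces to be points gives a $1$-stage. We need two operations on stages. The first adds the next homotopy group of $Y$ without changing $X$.

\begin{lemma}\label{raise}
Given a $k$-stage, there is a $(k+1)$-stage whose map $f_1:X\to T_1$ is a lift of $f$ along some $T_1\to T$, and such that $B_{f_1}\to B_f$ corresponds to $Y_{k+1}\to Y_k$.
\end{lemma}

\begin{proof}
Let $T^\circ\to T$ be the space whose fibre over $t$ is the space of lifts to $Y_{k+1}$ of the map $r:s^{-1}(t)\to Y_k$. This is the right adjoint of pullback along $s$, applied to $S\times_{Y_k}Y_{k+1}$. So, naturally in $W\to T$,
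\begin{equation}\label{adj}
\Map_T(W,T^\circ)\simeq\Map_{Y_k}(W\times_TS,\,Y_{k+1}).
\end{equation}
For $W$ in $B_f$, the right side is the fibre of $Y_{k+1}\to Y_k$ over the point $r(\ev W)$. This fibre is $K(\pi,k+1)$, where $\pi=\pi_{k+1}Y$, and it is connected. Hence $f$ has a lift $f^\circ:X\to T^\circ$, and
$$B_{f^\circ}\simeq B_f\times_{Y_k}Y_{k+1}\simeq Y_{k+1}.$$

The fibre of $s$ is also the fibre of $X\times_TS\to X$. So it is $\Omega X$, and its map to $S$ is null-homotopic. The fibre of $T^\circ\to T$ is therefore $\Map(\Omega X,K(\pi,k+1))$. Its homotopy groups $H^{k+1-j}(\Omega X;\pi)$ are finite dimensional rational vector spaces, and they vanish for $j>k+1$. Let $T_1$ be the universal cover of the component of $T^\circ$ which receives $X$. By the long exact sequence, $T_1$ is small.

Lift $f^\circ$ to $f_1:X\to T_1$. The map $B_{f_1}\to B_{f^\circ}$ is a connected covering of a simply connected space, hence an equivalence.

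Put $S_1=S\times_TT_1$. Then $X\times_{T_1}S_1=X\times_TS$ is contractible. Define $r_1$ as the composite $S_1\to S\times_TT^\circ\to Y_{k+1}$, where the second map is the counit of (\ref{adj}). By adjunction, $r_1\circ\ev$ is the equivalence $B_{f_1}\simeq Y_{k+1}$ just found.
\end{proof}

The second operation extends $X$ by higher homotopy groups which record the map $f$. As a result, only the symmetries of $X$ over $T$ survive.

\begin{lemma}\label{record}
Given a $k$-stage, let $N\ge2$ be such that $X$ and $T$ have no homotopy above degree $N$. There is a $k$-stage $f':X'\to T'$ with $P_NX'=X$, and an equivalence $B_{f'}\simeq B_f$ compatible with the maps to $Y_k$ and with $P_N:B\aut(X')\to B\aut(X)$. Moreover, for $j\ge2$ there is a homomorphism $\delta$ such that, in the sequence
$$\pi_jB_{f'}\to\pi_jB\aut(X')\xrightarrow{\ \delta\ }\pi_jB_f\to\pi_jB\aut(X),$$
the first two maps compose to this equivalence and the last two compose to the map induced by $P_N$.
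\end{lemma}

\begin{proof}
Take $T\to B\aut_*(\Phi)$ from Lemma \ref{approx}. It classifies a fibration $T'\to T$ with fibre $\Phi$ and with a section. Put $X'=X\times_TT'$. Then $X'$ and $T'$ are small, and $P_NX'=X$ because $\Phi$ is $N$-connected. Map $S$ to $T'$ by composing $s$ with the section, and keep $r$. Since $X'\times_{T'}S=X\times_TS$, this is a transversal.

Pullback along $T'\to T$ gives a map $B_f\to B_{f'}$, compatible with $\ev$ and with $P_N$. On loop spaces it is induced by the map of monoids
$$\Map_T(X,X)\to\Map_{T'}(X',X')=\Map_T(X',X).$$
This map is an equivalence, since the fibres of $X'\to X$ are $N$-connected and those of $X\to T$ have no homotopy above degree $N$. So $B_f\simeq B_{f'}$, and we have a $k$-stage.

Put $T^+=P_NB\aut(\Phi)$. By Lemma \ref{approx}, the map $T\to T^+$ is a universal covering. Let $f^+:X\to T^+$ be the composite. Then $B_f\to B_{f^+}$ is a covering, and so is an isomorphism on $\pi_j$ for $j\ge2$.

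Any space $W'\simeq X'$ is canonically a fibration over $P_NW'$ with fibre $\Phi$. Its classifying map makes $P_NW'$ a space over $T^+$. This construction defines a map $B\aut(X')\to B_{f^+}$ lifting $P_N$. If $W'=W\times_TT'$, the resulting space over $T^+$ is $W\to T\to T^+$. So the composite
$$B_f\simeq B_{f'}\to B\aut(X')\to B_{f^+}$$
is the covering above. Let $\delta$ be the map induced by $B\aut(X')\to B_{f^+}$ on $\pi_j$.
\end{proof}

\subsection{Proof of the Classifying Space Theorem}

Start with the trivial $1$-stage. Apply Lemma \ref{record} and then Lemma \ref{raise}, and repeat, using a strictly increasing sequence of integers $N_k$. We obtain $k$-stages $f_k:X_k\to T_k$ with $P_{N_k}X_{k+1}=X_k$.

Let $X=\lim X_k$. It is a rational space of finite type with $P_{N_k}X=X_k$. It is $N_1$-connected, and $N_1$ was arbitrary.

The tower of the $B_{f_k}$ is the Postnikov tower of $Y$. These spaces are simply connected, so the forgetful maps lift to a map of towers $B_{f_k}\to B\aut_1(X_k)$. By Lemma \ref{record}, for $j\ge2$ there are homomorphisms
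$$\pi_jB_{f_{k+1}}\to\pi_jB\aut_1(X_{k+1})\to\pi_jB_{f_k}\to\pi_jB\aut_1(X_k)$$
in which each composite of two consecutive maps is a transition map of one of the towers. Hence the two towers of homotopy groups have the same limit.

All these groups are finite dimensional rational vector spaces, so the $\lim^1$ terms vanish. Therefore
$$Y\simeq\lim B_{f_k}\simeq\lim B\aut_1(X_k).$$
Finally, $\Map(X,X)=\lim\Map(X,X_k)=\lim\Map(X_k,X_k)$. Using the vanishing of $\lim^1$ once more, the map $B\aut_1(X)\to\lim B\aut_1(X_k)$ is an equivalence. \qed

\begin{corollary}\label{fib}
For every conical datum there are a simply connected finite complex $B$ and a simply connected rational space $X$ such that the strong equivalence classes of fibrations over $B$ with fibre $X$ correspond bijectively to $V(\Q)/G(\Q)$.
\end{corollary}

\begin{proof}
Take $\g$ from \S\ref{pfmain}, with weights at most $m$, and move $\g^i_w$ to degree $i-8w$. The result $\g'$ is a Lie model of a small space $Y$. Choose $X$ with $B\aut_1(X)\simeq Y$. Let $B$ be the $m$th James reduced product of $S^8$, which is formal with cohomology $\Q[u]/(u^{m+1})$.

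The classes in question are the based homotopy classes of maps $B\to B\aut(X)$. Since $B$ is simply connected, they form the set $[B,Y]$. This is the set of gauge classes of Maurer--Cartan elements in $H^*(B)\otimes\g'$ \cite{Be}. In degrees $0$, $1$ and $2$, that dg Lie algebra is $\bigoplus_wu^w\otimes\g'_w=\g$.
\end{proof}

\subsection{Open questions}

Theorem \ref{real}(a) keeps the weights but does not control $\Aut H$, while (b) controls $\Aut H$ but rescales the weights. We have not proved that both can be prescribed at once. Our algebras also have very large dimension and top degree, and it would be interesting to know how small they can be taken.

The space $X$ of Theorem \ref{baut} has infinitely many nonzero homotopy groups, as it must in general \cite{LS,BLZ}. We do not determine which $Y$ are realized, in all degrees, by finite complexes. Nor do we treat spaces $Y$ that are not of finite type.

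\end{document}
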